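\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\val}{\operatorname{val}}

\begin{document}

\title{Frustration-free certificates with exponential tails for gapped ground states in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Ground states of local Hamiltonians are, in general, hard to compute and hard to certify. Frustration-free Hamiltonians are an exception as regards certification: they are sums of local positive terms that each annihilate the ground states, and this decomposition is a dual certificate for a semidefinite relaxation. Kitaev conjectured that every gapped phase with locally indistinguishable ground states contains a gapped Hamiltonian of this kind. We prove the quasi-local version of the conjecture, in every dimension. The new Hamiltonian has the same ground space as the given one, its gap is at least as large, and its terms have exponentially decaying tails.

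The ground space is not known explicitly. We therefore build the certificate from first-order optimality conditions, and show that the Lagrange multipliers can be chosen exponentially localized. The same construction gives an exact quasi-adiabatic continuation with exponential tails along any gapped path. It also shows that the relaxation converges exponentially fast for weak perturbations of topologically ordered commuting models. An example shows that, in general, the change of Hamiltonian cannot be avoided.

\vspace{3mm}
\noindent Keywords: Gapped Hamiltonians; Frustration-freeness; Dual certificates; Semidefinite programming; Quasi-adiabatic continuation.
\end{abstract}

\section{Introduction}

Finding the ground state of a quantum spin system is an optimization problem over a space of exponentially large dimension. Since the energy depends only on local density matrices, a classical way to simplify it is to optimize over those directly, asking that they agree on overlaps but not that they come from a global state. The result is a semidefinite program (SDP) whose value is a lower bound on the ground energy~\cite{anderson,kull}.

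When this relaxation is tight, a dual solution writes the Hamiltonian, minus its ground energy, as a sum of local positive semidefinite terms. Each term then annihilates the ground states. Hamiltonians in this form are called \emph{frustration-free}. Several basic tools of the field were developed for them, among which the detectability lemma~\cite{aalv} and the stability theorems for the spectral gap~\cite{bhm,bh,mz}.

Generic Hamiltonians are frustrated, so one would like to know how much is lost by this restriction. Kitaev conjectured that, for gapped phases of matter, nothing is. In the formulation recorded by Swingle and McGreevy~\cite[\S8.4, Conj.\,2]{sm}, every gapped phase with locally indistinguishable ground states should contain a \emph{gapped} Hamiltonian $\sum_x M_x^*M_x$ in which each $M_x$ annihilates the ground space. They distinguish a strictly local version, where $M_x$ has finite range, from a quasi-local version, where $M_x$ may have tails.

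Part of this has long been known. Hastings~\cite{hastings06} and Kitaev~\cite[App.\,D.1.2]{kitaev06} showed that a gapped Hamiltonian can be split into quasi-local terms that each have the ground state as an eigenvector. Their method gives either an approximate statement, or an exact one with tails that decay more slowly than any exponential. The terms need not be positive, as Sengoku, Po and Watanabe recently illustrated on the transverse-field Ising chain~\cite{spw}. Squaring them restores positivity, but it is then unclear that the gap survives~\cite{sm}.

Frustration-free gapped Hamiltonians with exponential tails are available for free fermions~\cite{kitaev06,spw}. For spin chains, they follow from the theorem of De Roeck, Fraas and Carvalho that gapped ground states are short-range entangled~\cite{dfc}. Both arguments rest on a normal form for the ground state. No such normal form is available for interacting systems in higher dimension, which may be topologically ordered.

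This paper proves the quasi-local version of Kitaev's conjecture on every graph of polynomial growth, with exponential tails. We assume a spectral gap and local indistinguishability of the ground states, and nothing about the phase. The second assumption is void if the ground state is unique.

We share the dual-certificate viewpoint of Bandeira, Boumal and Singer~\cite{bbs}, who proved tightness of an SDP for angular synchronization at an optimizer that has no closed form. They read off a candidate dual certificate from the first-order optimality conditions. Complementary slackness then holds by construction, and only positivity is left to establish. Here, the first-order condition says that the ground space is invariant under the dynamics, and the Lagrange multipliers are filtered energy currents, as in~\cite{kitaev06}. We add two ingredients. First, positivity can be imposed by taking absolute values, which preserves complementary slackness, the gap and the decay. Second, the multipliers are determined only through their action on the ground space, and this freedom suffices to localize them exponentially.

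The second ingredient has a use of its own. Along a gapped path of Hamiltonians, ground spaces are related by a quasi-local unitary flow~\cite{hw,bmns}. The standard exact generator has subexponential tails, while Gaussian filters give exponential tails at the price of an error~\cite{hw,bdfw}. An exact, exponentially local flow was constructed by De Roeck and Sch\"utz for weak perturbations of non-interacting spins~\cite{ds}. We obtain one for every gapped path.

Finally, convergence rates of semidefinite hierarchies for ground energies are an active subject; see~\cite{kull,klm,abrb,lrb}. Our contribution there concerns weak perturbations of topologically ordered models.

\subsection{Contribution}

Let $H=\sum_x h_x$ be a finite-range Hamiltonian with gap $\gamma$ above a locally indistinguishable ground space, with projector $P$. Our main result provides operators $M_x$ with exponential tails such that $M_xP=0$ and $\sum_xM_x^*M_x\succeq\gamma(1-P)$ (Thm.~\ref{thm:main}). The segment from $H$ to this new Hamiltonian is gapped. One cannot require the two Hamiltonians to be equal (Prop.~\ref{prop:toric}), but this does hold, up to an exponentially small error, near commuting models with local topological order (Thm.~\ref{thm:tight}). The positive results, including the exponentially local flow (Thm.~\ref{thm:flow}), all derive from Lemma~\ref{lem:main}. We do not address the strictly local version of the conjecture.

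\subsection{Notation}

The $n\geq2$ sites form a connected graph of diameter $D$, whose balls satisfy $|B(x,r)|\leq\nu(1+r)^d$ for all $x$ and $r\geq0$. Each site carries a finite-dimensional Hilbert space. For an operator $A$, $A^*$ is the adjoint, $\|A\|$ is the operator norm and $|A|=(A^*A)^{1/2}$.

The map $\cE_{x,r}$ is the normalized partial trace over the complement of $B(x,r)$, tensored with the identity there. It is a positive contraction, and $\|A-\cE_{x,r}A\|\leq2\|A-A'\|$ for any $A'$ supported in $B(x,r)$. We say $A$ is \emph{$(a,\xi)$-localized at $x$} if
\[
\|A\|\leq a\qquad\text{and}\qquad\|A-\cE_{x,r}A\|\leq ae^{-r/\xi}\quad\text{for all }r\geq0.
\]
Unless stated otherwise, $C$ denotes a constant that depends only on $\nu$, $d$ and the gap $\gamma$, and may change from line to line.

\section{The local constraints problem}

We consider Hamiltonians $H=\sum_xh_x$, where $h_x$ is Hermitian, supported in $B(x,1)$, and $\|h_x\|\leq1$. Any bounded finite-range interaction takes this form after adding edges to the graph and rescaling. Let $E_0$ be the smallest eigenvalue of $H$. For $0<\gamma\leq1$, we call $H$ \emph{$\gamma$-gapped} if
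\begin{align}
\spec(H)\subset[E_0,E_0+\gamma/4]\cup[E_0+\gamma,\infty).
\label{eq:gap}
\end{align}
Let $P$ be the spectral projector for the first interval, and $Q=1-P$. We refer to the range of $P$ as the ground space, so that a splitting of the ground levels is allowed.

Let $c_x$ be the average of $h_x$ over the lowest eigenspace of $H$. Then $\sum_xc_x=E_0$. We measure local distinguishability by
\[
\eta=\max_x\|P(h_x-c_x)P\|.
\]
If $P$ has rank one, then $\eta=0$. If every $Ph_xP$ is within $\eta'$ of a multiple of $P$, then $\eta\leq2\eta'$.

For $r\geq1$, the relaxation of interest has one density matrix $\rho_x$ for each ball $B(x,r)$:
\begin{align}
\min_{(\rho_x)}\ \sum_x\Tr(\rho_xh_x),\ \textrm{ subject to $\rho_x$ and $\rho_y$ agreeing on }B(x,r)\cap B(y,r).
\tag{SDP$_r$}\label{eq:SDP}
\end{align}
Its value $\val_r$ is at most $E_0$. The multipliers for the constraints are Hermitian operators $J_{xy}=-J_{yx}$ supported on the overlaps. They certify that $\val_r=E_0$ as soon as
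\begin{align}
S_x=h_x-c_x-\sum_yJ_{xy}\succeq0\qquad\textrm{for all }x.
\label{eq:dual}
\end{align}
Indeed, the multipliers cancel in $\sum_x\Tr(\rho_xS_x)$. Likewise $\sum_xS_x=H-E_0$, so~\eqref{eq:dual} forces each $S_x$ to annihilate the lowest eigenvectors. This is complementary slackness.

Tails are unavoidable if we wish to keep the given ground space. If the reduced states of $P$ on balls of radius $r$ have full rank, then no nonzero operator supported in such a ball annihilates $P$.

\subsection{A detour through superpolynomial tails}

The question of positivity is best seen in a simpler setting. Assume the ground state $\Omega$ is unique, and accept tails that decay faster than any power. Write $\tau_t(A)=e^{itH}Ae^{-itH}$. For $f\in L^1(\RR)$, let
\[
f[A]=\int f(t)\,\tau_t(A)\,dt,\qquad\hat f(\omega)=\int f(t)e^{i\omega t}\,dt.
\]
In an eigenbasis of $H$, the map $A\mapsto f[A]$ multiplies the entry $A_{EE'}$ by $\hat f(E-E')$.

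Following~\cite{kitaev06}, pick a real Schwartz function $f$ with $\hat f(0)=1$ and $\hat f$ supported in $(-\gamma,\gamma)$, and set $S_x=f[h_x]-c_x$. Then
\[
\sum_xS_x=H-E_0\qquad\textrm{and}\qquad S_x\Omega=0.
\]
By the Lieb--Robinson bound, $S_x$ has superpolynomially decaying tails. Thus $S_x$ has all the features of a certificate except positivity.

Replace $S_x$ by $|S_x|$. This operator is positive semidefinite and still annihilates $\Omega$. Unlike $S_x^2$, it dominates $S_x$, so that $\sum_x|S_x|\succeq H-E_0$ and the gap is preserved. The absolute value is not smooth, but it preserves fast decay, because
\begin{align}
\|X^\alpha-Y^\alpha\|\leq\|X-Y\|^\alpha\qquad\textrm{for }X,Y\succeq0,\ 0<\alpha\leq1.
\label{eq:holder}
\end{align}
This classical inequality~\cite[Ch.\,X]{bhatia} follows from operator monotonicity: with $t=\|X-Y\|$, we have $X^\alpha\preceq(Y+t)^\alpha\preceq Y^\alpha+t^\alpha$. Applied to $S_x^2$ and $(\cE_{x,r}S_x)^2$, it shows that the tail of $|S_x|$ is at most a constant times the square root of the tail of $S_x$.

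No choice of $f$ yields exponential tails by this argument. If $f$ decays exponentially, then $\hat f$ is analytic near the real axis and cannot vanish on a half-line.

\subsection{The Hamiltonian must be allowed to change}

One might hope that a better choice of multipliers makes the absolute value unnecessary. The next example rules this out, even when the ground states are exactly indistinguishable.

Consider the toric code~\cite{kitaev03} on an $N\times N$ torus, with two qubits per site and the $\ell_\infty$ distance. Let $n_v$ and $n_p$ be the projectors onto violation of the star $v$ and of the plaquette $p$. Fix a vertex $o$ and let
\[
H=\frac12\Big(\sum_pn_p+\sum_{v\neq o}n_v-\frac12n_o\Big).
\]
The number of violated stars is always even. Hence $H$ has the ground space of the toric code, with $E_0=0$, gap $1/4$ and $\eta=0$.

\begin{proposition}\label{prop:toric}
Fix $a,\xi>0$. For $N$ large enough, $H$ is not of the form $\sum_xp_x$ with each $p_x$ positive semidefinite and $(a,\xi)$-localized at $x$.
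\end{proposition}
\begin{proof}
Choose vertices $u,v$ so that $o,u,v$ are at mutual distance at least $N/4$. For an even subset $T\subset\{o,u,v\}$, let $\rho_T$ be the maximally mixed state on the subspace where the stars in $T$, and nothing else, are violated. Set
\[
\varphi=\tfrac12\big(\rho_{\{o,u\}}+\rho_{\{o,v\}}-\rho_{\{u,v\}}+\rho_\emptyset\big).
\]
Then $\Tr(\varphi H)=-1/4$, and $\varphi$ has trace norm at most $2$.

Let $r=N/20$. Two distinct states $\rho_T,\rho_{T'}$ are conjugate under a string operator joining the two vertices of $T\triangle T'$. If both vertices are farther than $r+2$ from $x$, the string can avoid $B(x,r)$, and the two states agree on that ball. At most one of $o,u,v$ lies within distance $r+2$ of $x$. If it is $o$, then $\varphi$ agrees with $\rho_{\{o,u\}}$ on $B(x,r)$. In all other cases it agrees with $\rho_\emptyset$.

Thus $\Tr(\varphi\,\cE_{x,r}p_x)\geq0$ for every $x$. Summing over $x$ gives $-1/4\geq-2aN^2e^{-r/\xi}$, which fails for large $N$.
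\end{proof}

\subsection{Back to exponential tails}

We now return to the general setting~\eqref{eq:gap}. The proof proceeds as follows.
\begin{enumerate}
\item The ground space satisfies the first-order optimality condition $[H,P]=0$. We use it to solve the complementary slackness equations for the products $J_{xy}P$ (Section~\ref{sec:main}).
\item These equations leave the block $QJ_{xy}Q$ free. We use that block to improve locality.
\item Gaussian filters give operators of range $R$ whose action on $P$ is correct up to an error exponentially small in $R$ (Lemma~\ref{lem:filter}). The estimate concerns only their action on $P$, and does not make them converge in norm.
\item A local operator that is small on the ground space can be replaced by a local operator that is small in norm. Its range doubles, and its action on $P$ changes by a far smaller amount (Lemma~\ref{lem:shrink}).
\item Applying this to successive corrections produces a series that converges in norm, exponentially fast in the range. Its sum is an exact multiplier (Section~\ref{sec:construction}).
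\item The resulting $S_x$ annihilates the ground space exactly, and so does $|S_x|^{1/2}$.
\end{enumerate}

This leads to our main theorem. Its constants do not depend on the size of the system or on the local dimensions.

\begin{theorem}\label{thm:main}
There are constants $C=C(\nu,d,\gamma)$ and $\xi=c(\nu,d)/\gamma$ with the following property. For every $\gamma$-gapped $H$, there exist Hermitian operators $M_x$, with $\|M_x\|\leq C$, such that
\begin{align}
M_xP&=0,\label{eq:m1}\\
\hat H:=\sum_xM_x^*M_x&\succeq(H-E_0)Q\succeq\gamma Q,\label{eq:m2}\\
\|M_x-\cE_{x,r}M_x\|&\leq C\big(e^{-r/\xi}+\eta^{1/4}\big)\quad\textrm{for all }r\geq0.\label{eq:m3}
\end{align}
Furthermore, for all $s\in[0,1]$, the operator $(1-s)(H-E_0)+s\hat H$ commutes with $P$, has spectrum in $[0,\gamma/4]$ on the range of $P$, and is at least $\gamma$ on the range of $Q$.
\end{theorem}

If the ground state is unique, then $M_x$ is $(C,\xi)$-localized at $x$. More generally, suppose $\eta\leq a_0e^{-D/\xi_0}$, which is the usual meaning of local indistinguishability. The left side of~\eqref{eq:m3} vanishes for $r\geq D$, so $M_x$ is again exponentially localized, with length $\max(\xi,4\xi_0)$. If $\eta$ is only superpolynomially small in $D$, the tails are superpolynomial. In each case $\hat H$ is a gapped frustration-free Hamiltonian in the phase of $H$, as conjectured.

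\section{Main result}\label{sec:main}

This section states the technical lemma behind Theorem~\ref{thm:main} and derives its consequences. Let $H$ be $\gamma$-gapped. For an operator $A$, define $\cI(A)$ in an eigenbasis of $H$ by
\[
\cI(A)_{EE'}=\frac{A_{EE'}}{i(E-E')}
\]
if exactly one of $E,E'$ lies in $[E_0,E_0+\gamma/4]$, and by $\cI(A)_{EE'}=0$ otherwise. The map $\cI$ is linear, preserves Hermiticity and satisfies
\begin{align}
i[H,\cI(A)]=\cI(i[H,A])=QAP+PAQ.
\label{eq:inverse}
\end{align}
The operator $\cI(A)$ is not local, but only its action on the ground space will matter.

\begin{definition}[corrector]
Let $A$ be Hermitian. A Hermitian operator $K$ is a \emph{corrector} for $A$ if $KP=\cI(A)P$.
\end{definition}

\begin{lemma}\label{lem:main}
Let $H$ be $\gamma$-gapped, and let $A$ be Hermitian and supported in $B(x,3)$, with $\|A\|\leq2$. Then $A$ has a corrector $K_x(A)$ that is $(C,\xi)$-localized at $x$, with $\xi=c(\nu,d)/\gamma$. It depends continuously on the pair $(H,A)$.
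\end{lemma}

The proof is in Section~\ref{sec:proof}. We first show how the lemma yields the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We look for antisymmetric multipliers that solve
\begin{align}
\sum_yJ_{xy}P=Qh_xP\qquad\textrm{for all }x.
\label{eq:slack}
\end{align}
Summing over $x$ shows that this requires $QHP=0$, which is the first-order condition. By~\eqref{eq:inverse}, $Qh_xP=\sum_y\cI(i[h_y,h_x])P$, and this suggests
\[
J_{xy}=\tfrac12\Big(K_x\big(i[h_y,h_x]\big)-K_y\big(i[h_x,h_y]\big)\Big)\quad\textrm{if }\dist(x,y)\leq2,
\]
with $J_{xy}=0$ otherwise. The commutator $[h_y,h_x]$ vanishes when $\dist(x,y)>2$. Otherwise it has norm at most $2$ and is supported in $B(x,3)\cap B(y,3)$, so Lemma~\ref{lem:main} applies. We have $J_{xy}=-J_{yx}$ and $J_{xy}P=\cI(i[h_y,h_x])P$. Hence~\eqref{eq:slack} holds.

Define the Hermitian operators
\[
S_x=h_x-c_x-\sum_yJ_{xy}-P(h_x-c_x)P,\qquad M_x=(S_x^2)^{1/4}.
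\]
By~\eqref{eq:slack}, $S_xP=0$, which gives~\eqref{eq:m1}. By antisymmetry,
\[
\sum_xS_x=H-E_0-P(H-E_0)P=(H-E_0)Q.
\]
Since $M_x^*M_x=|S_x|\succeq S_x$, we obtain~\eqref{eq:m2}.

Only a bounded number of the $J_{xy}$ are nonzero for each $x$. Thus $\|S_x\|\leq C$, and $S_x'=\cE_{x,r}S_x$ satisfies $\|S_x-S_x'\|\leq Ce^{-r/\xi}+2\eta$, with $\xi$ as in the lemma. The operator $(S_x'^2)^{1/4}$ is supported in $B(x,r)$, and~\eqref{eq:holder} gives
\[
\|M_x-(S_x'^2)^{1/4}\|\leq\|S_x^2-S_x'^2\|^{1/4}\leq C\big(e^{-r/(4\xi)}+\eta^{1/4}\big).
\]
This is~\eqref{eq:m3}, after renaming $4\xi$ as $\xi$. The last claim follows from~\eqref{eq:gap}, \eqref{eq:m1} and~\eqref{eq:m2}.
\end{proof}

The second consequence is an exact quasi-adiabatic continuation with exponential tails.

\begin{theorem}\label{thm:flow}
Let $H(s)=\sum_xh_x(s)$ be $\gamma$-gapped for all $s\in[0,1]$, with $h_x$ continuously differentiable and $\|h_x'(s)\|\leq1$. There are Hermitian operators $K_x(s)$, continuous in $s$ and $(C,\xi)$-localized at $x$, such that the solution of
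\begin{align}
U'(s)=-i\sum_xK_x(s)\,U(s),\qquad U(0)=1,
\label{eq:flow}
\end{align}
satisfies $P(s)=U(s)P(0)U(s)^*$.
\end{theorem}
\begin{proof}
Let $K_x(s)$ be any corrector for $h_x'(s)$ that is continuous in $s$ and localized as required. Lemma~\ref{lem:main} provides one. By~\eqref{eq:gap}, $P(s)$ is continuously differentiable. Differentiating $P^2=P$ shows that $PP'P=QP'Q=0$. Differentiating $[H,P]=0$ and applying~\eqref{eq:inverse} then gives
\[
P'=\cI(i[H,P'])=-\cI(i[H',P])=-i[\cI(H'),P].
\]
Correctors are Hermitian, so $[K_x,P]=[\cI(h_x'),P]$. Hence $P'=-i[\sum_xK_x,P]$, and $U^*PU$ is constant.
\end{proof}

The third consequence is a regime in which the relaxation for $H$ itself is exponentially accurate. Let $q_x$ be commuting projectors supported in $B(x,1)$, with $P^0=\prod_x(1-q_x)\neq0$, and let $\Pi_{x,r}=\prod_{y\in B(x,2r+2)}(1-q_y)$. We say they have \emph{local topological order up to the integer scale $L$} if, for all $x$, all integers $0\leq r\leq L$ and all $A$ supported in $B(x,r)$,
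\begin{align}
\Pi_{x,r}A\,\Pi_{x,r}\textrm{ is a multiple of }\Pi_{x,r}.
\label{eq:ltqo}
\end{align}
For the toric code, this holds with $L$ proportional to the side of the torus~\cite{bhm}.

\begin{theorem}\label{thm:tight}
There are $\varepsilon_0,C,\xi>0$, depending only on $\nu$ and $d$, with the following property. Assume~\eqref{eq:ltqo} with $L\geq C\log n$. Let
\[
H=\sum_x\big(\tfrac12q_x+\varepsilon v_x\big),\qquad|\varepsilon|\leq\varepsilon_0,
\]
where $v_x$ is Hermitian, supported in $B(x,1)$, and $\|v_x\|\leq1$. Then $H-E_0=\sum_xp_x+Z$, where $p_x\succeq0$ is $(C,\xi)$-localized at $x$ and $\|Z\|\leq Cne^{-L/\xi}$. Furthermore,
\[
0\leq E_0-\val_{2r}\leq Cn^2e^{-r/\xi}\qquad\textrm{for }1\leq r\leq L.
\]
\end{theorem}

We prove this in Section~\ref{sec:tight}.

\section{The proof}\label{sec:proof}

We use two standard forms of the Lieb--Robinson bound; see~\cite[\S\S3--4]{nsy}.

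\begin{enumerate}
\item[(LR1)] There are $C$ and $v\geq1$, depending only on $\nu$ and $d$, such that for all $A$ supported in $B(x,R)$, $R\geq1$, and all $t$,
\[
\|\tau_t(A)-\cE_{x,2R}\tau_t(A)\|\leq CR^de^{v|t|-R}\|A\|.
\]
\item[(LR2)] Let $U$ solve~\eqref{eq:flow}, where each $K_x(s)$ is Hermitian, continuous in $s$ and $(a_1,\xi_1)$-localized at $x$. If $A$ is $(a,\xi_2)$-localized at $x$, then $U(s)^*AU(s)$ and $U(s)AU(s)^*$ are $(C_3a,\xi_3)$-localized at $x$ for $s\in[0,1]$. The constants $C_3,\xi_3$ depend only on $\nu,d,a_1,\xi_1,\xi_2$.
\end{enumerate}

Throughout, $\mu=\gamma/(200v^2)$.

\subsection{Gaussian filters give approximate correctors}

For $R\geq1$, let $\sigma=\sqrt{R/\gamma}\geq1$ and define
\begin{align*}
G_R(t)&=\frac{e^{-t^2/(2\sigma^2)}}{\sqrt{2\pi}\,\sigma},&
W_R(t)&=-\operatorname{sgn}(t)\int_{|t|}^\infty\frac{\sin(\gamma u/2)}{\pi u}\,e^{-u^2/(2\sigma^2)}\,du.
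\end{align*}
The first filter is an average over time. The second approximates $\cI$. The following estimates are of a familiar type~\cite{hw,hastings06,bdfw}, and we verify them in Appendix~\ref{app:filter}.

\begin{lemma}\label{lem:filter}
Let $A$ be supported in $B(x,R)$, $R\geq1$. Then $\|W_R[A]\|\leq6R\|A\|/\gamma$, and each of the four norms
\begin{align*}
&\|G_R[A]-\cE_{x,2R}G_R[A]\|,&&\|W_R[A]-\cE_{x,2R}W_R[A]\|,\\
&\|Q\,G_R[A]\,P\|,&&\|W_R[A]P-\cI(A)P\|
\end{align*}
is at most $Ce^{-\mu R}\|A\|$.
\end{lemma}

\subsection{Operators that are small on the ground space can be shrunk}

The next lemma is the central step. It can be viewed as a local and quantitative form of the approximation step in Kadison's transitivity theorem~\cite{kadison}. The use of low spectral subspaces of a filtered, truncated operator goes back to Hastings' proof of the area law~\cite{hastings07}.

\begin{lemma}\label{lem:shrink}
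Let $R\geq1$ and $e^{-\mu R}\leq\theta\leq1$. Let $A$ be Hermitian and supported in $B(x,R)$, with $\|A\|\leq1$ and $\|AP\|^2\leq\theta$. There is a Hermitian $A^\flat$, supported in $B(x,2R)$, such that
\[
\|A^\flat\|\leq CR^{(d+1)/4}\theta^{1/4}\qquad\textrm{and}\qquad\|(A-A^\flat)P\|\leq Ce^{-\mu R}/\theta.
\]
For fixed $R$ and $\theta$, it depends continuously on $(H,A)$.
\end{lemma}
\begin{proof}
Let $\tilde X=G_R[A^2]$ and $X=\cE_{x,2R}\tilde X$. Both are positive semidefinite. Let $\chi$ equal $1$ on $[0,2\theta]$, equal $0$ on $[3\theta,\infty)$, and be affine in between. Set $Y=\chi(X)$ and
\[
A^\flat=A-(1-Y)A(1-Y)=YA+(1-Y)AY.
\]
This operator is Hermitian, supported in $B(x,2R)$ and continuous in $(H,A)$. Moreover,
\[
\|(A-A^\flat)P\|\leq\|(1-Y)P\|\qquad\textrm{and}\qquad\|A^\flat\|\leq2\|AY\|.
\]
We bound these two quantities in turn.

Since $P$ commutes with $H$, we have $\|P\tilde XP\|\leq\|PA^2P\|\leq\theta$. By Lemma~\ref{lem:filter},
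\[
XP=P\tilde XP+F,\qquad F=Q\tilde XP+(X-\tilde X)P,\qquad\|F\|\leq Ce^{-\mu R}.
\]
Let $\Pi$ be the spectral projector of $X$ for $(2\theta,\infty)$. Multiplying by $\Pi$ on the left gives $X(\Pi P)=(\Pi P)(P\tilde XP)+\Pi F$. Taking norms,
\[
2\theta\|\Pi P\|\leq\theta\|\Pi P\|+\|F\|.
\]
As $1-Y=(1-Y)\Pi$, we conclude that $\|(1-Y)P\|\leq\|F\|/\theta\leq Ce^{-\mu R}/\theta$.

Now let $\psi$ be a unit vector in the spectral subspace of $X$ for $[0,3\theta]$, which contains the range of $Y$. Then $\psi^*\tilde X\psi\leq3\theta+Ce^{-\mu R}\leq C\theta$. Consider
\[
\phi(t)=\psi^*\tau_t(A^2)\psi,\qquad b=\phi(0)=\|A\psi\|^2\leq1.
\]
The function $\phi$ is nonnegative. It is Lipschitz with constant $\|[H,A^2]\|\leq m$, where $m=2|B(x,R+1)|$. On the interval $|t|\leq b/(2m)$, which lies in $[-\sigma,\sigma]$, we thus have $\phi(t)\geq b/2$ and $G_R(t)\geq1/(5\sigma)$. Consequently,
\[
C\theta\geq\psi^*\tilde X\psi=\int G_R(t)\phi(t)\,dt\geq\frac{b^2}{10m\sigma}.
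\]
Since $m\sigma\leq CR^{d+1}$, this gives $\|A\psi\|=\sqrt b\leq CR^{(d+1)/4}\theta^{1/4}$. The same bound holds for $\|AY\|$, because $\|Y\|\leq1$.
\end{proof}

The lemma loses a power in the first bound, where $\|AP\|\leq\theta^{1/2}$ becomes $\theta^{1/4}$. This is harmless. The iteration below feeds back only the second bound.

\subsection{Construction of the exact corrector}\label{sec:construction}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Let $T=\cI(A)P$ and $r_k=2^kr_0$. The radius $r_0\geq6$ depends only on $\nu,d,\gamma$, and is taken large enough for the inequalities below. None of the constants $C$ in this proof depends on $r_0$. Define
\[
A_k=\cE_{x,r_k}W_{r_k/2}[A].
\]
This operator is Hermitian and supported in $B(x,r_k)$. By Lemma~\ref{lem:filter},
\begin{align}
\|A_k\|\leq6r_k/\gamma\qquad\textrm{and}\qquad\|A_kP-T\|\leq Ce^{-\mu r_k/2}\leq e^{-\mu r_k/8}.
\label{eq:Ak}
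\end{align}

We construct Hermitian operators $K^{(k)}$, supported in $B(x,r_k)$, such that
\begin{align}
\|K^{(k)}P-T\|\leq e^{-\mu r_k/8}\qquad\textrm{and}\qquad\|K^{(k+1)}-K^{(k)}\|\leq e^{-\mu r_k/20}.
\label{eq:induction}
\end{align}
Start with $K^{(0)}=A_0$. Suppose $K^{(0)},\ldots,K^{(k)}$ have been constructed. For $r_0$ large, $\sum_je^{-\mu r_j/20}\leq1$, so $\|K^{(k)}\|\leq6r_0/\gamma+1$. The difference $\Delta=A_k-K^{(k)}$ is supported in $B(x,r_k)$ and satisfies
\[
\|\Delta\|\leq m_k:=13r_k/\gamma,\qquad\|\Delta P\|\leq2e^{-\mu r_k/8}.
\]
Since $m_k\geq2$, Lemma~\ref{lem:shrink} applies to $\Delta/m_k$ with $R=r_k$ and $\theta=e^{-\mu r_k/4}$. Set
\[
K^{(k+1)}=K^{(k)}+m_k(\Delta/m_k)^\flat.
\]
This operator is supported in $B(x,r_{k+1})$. Lemma~\ref{lem:shrink} and~\eqref{eq:Ak} give
\begin{align*}
\|K^{(k+1)}-K^{(k)}\|&\leq Cr_k^{1+(d+1)/4}e^{-\mu r_k/16}\leq e^{-\mu r_k/20},\\
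\|K^{(k+1)}P-T\|&\leq Ce^{-\mu r_k/2}+Cr_ke^{-3\mu r_k/4}\leq e^{-\mu r_k/4}=e^{-\mu r_{k+1}/8},
\end{align*}
for all $k$, provided $r_0$ is large. This establishes~\eqref{eq:induction}.

The sequence $K^{(k)}$ therefore converges in norm to a Hermitian operator $K$, with $KP=T$ and $\|K\|\leq6r_0/\gamma+1$. For $r\geq r_0$, choose $k$ with $r_k\leq r<2r_k$. Then
\[
\|K-\cE_{x,r}K\|\leq2\|K-K^{(k)}\|\leq2\sum_{j\geq k}e^{-\mu r_j/20}\leq4e^{-\mu r/40}.
\]
For $r<r_0$, use the bound on $\|K\|$. Thus $K$ is localized at $x$ with length $40/\mu$, and with a prefactor depending only on $\nu,d,\gamma$. Each $K^{(k)}$ is continuous in $(H,A)$ and the convergence is uniform, so $K$ is continuous as well.
\end{proof}

\begin{remark}[About symmetries]
The construction involves no arbitrary choices. Every step commutes with on-site unitaries and with automorphisms of the graph. Hence any such symmetry that permutes the terms $h_x$ along with their centers permutes the constraints $M_x$ in the same way. In particular, translation invariance on a torus is preserved.
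\end{remark}

\subsection{A sufficient condition for tightness}\label{sec:tight}

It remains to prove Theorem~\ref{thm:tight}. We first check that a certificate with tails gives a bound for~\eqref{eq:SDP}.

\begin{lemma}\label{lem:sdp}
Suppose $H-E_0=\sum_xp_x+Z$, where $p_x\succeq0$ is $(a,\xi)$-localized at $x$. Then, for $r\geq1$,
\[
E_0-\val_{2r}\leq(2n+1)\big(nae^{-r/\xi}+\|Z\|\big).
\]
\end{lemma}
\begin{proof}
A feasible family of radius $2r$ defines a linear functional $\rho$ on the span of the operators supported in balls of radius $2r$. Indeed, expand in a basis of product operators built from on-site bases containing the identity. A basis element has the same expectation in all the $\rho_x$ whose ball contains its support. The functional $\rho$ restricts to a state on each ball.

Let $Z'=H-E_0-\sum_x\cE_{x,r}p_x$. Then $\|Z'\|\leq nae^{-r/\xi}+\|Z\|$, and $Z'$ is a sum of terms supported in balls of radius $r$. Enumerate the sites as $y_1,\ldots,y_n$, and let $\mathcal{T}_j$ be the normalized partial trace over the first $j$ of them. We have
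\[
Z'=\mathcal{T}_nZ'+\sum_{j=1}^n(\mathcal{T}_{j-1}-\mathcal{T}_j)Z'.
\]
The first term is a scalar of modulus at most $\|Z'\|$. The map $\mathcal{T}_{j-1}-\mathcal{T}_j$ annihilates every term whose support misses $y_j$. Hence the $j$th summand is supported in $B(y_j,2r)$, and its norm is at most $2\|Z'\|$. Since $\rho(\cE_{x,r}p_x)\geq0$, we get $\rho(H)-E_0\geq\rho(Z')\geq-(2n+1)\|Z'\|$.
\end{proof}

The remaining argument is perturbative, as in~\cite{bbs}: each term of the certificate keeps its kernel, and a margin in the unperturbed terms absorbs the perturbation. Its organization, including the splitting into local terms with a prescribed kernel, is that of the stability proofs~\cite{bhm,bh,mz}. Theorem~\ref{thm:flow} is what makes the tails exponential.

\begin{proof}[Proof of Theorem~\ref{thm:tight}]
Let $H(s)=\sum_x(\frac12q_x+s\varepsilon v_x)$, with $|\varepsilon|\leq1/2$. Let $s_*\in[0,1]$ be maximal such that $H(s)$ is $\frac14$-gapped on $[0,s_*]$. On this interval, let $K_x(s)$ be the corrector for $v_x$ from Lemma~\ref{lem:main}, and let $U$ be the flow generated by the operators $\varepsilon K_x(s)$. As in Theorem~\ref{thm:flow}, $U^*P(s)U=P^0$. Differentiating $U^*H(s)U$ gives
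\[
U(s_*)^*H(s_*)U(s_*)=\frac12\sum_xq_x+\sum_xw_x,\qquad w_x=\varepsilon\int_0^{s_*}U^*\big(v_x-i[H(s),K_x]\big)U\,ds.
\]
By~\eqref{eq:inverse}, $(v_x-i[H(s),K_x])P(s)=P(s)v_xP(s)$. Hence the Hermitian operator $w_x$ commutes with $P^0$. The commutator $[H(s),K_x]$ is exponentially localized, since $H(s)$ has finite range. By (LR2), $w_x$ is therefore $(C|\varepsilon|,\xi)$-localized at $x$, for some $C,\xi$ depending only on $\nu,d$.

Fix $x$, and write $\alpha_r=C|\varepsilon|e^{-r/\xi}$ and $w_{x,r}=\cE_{x,r}w_x$. By~\eqref{eq:ltqo}, $P^0w_{x,L}P^0=a_xP^0$ for a real $a_x$ with $|a_x|\leq\alpha_0$. Since $w_x$ commutes with $P^0$, it follows that $\|(w_x-a_x)P^0\|\leq\alpha_L$. Now apply~\eqref{eq:ltqo} to $(w_{x,r}-a_x)^2$. As $0\neq P^0\preceq\Pi_{x,r}$, we find
\[
\|(w_{x,r}-a_x)\Pi_{x,r}\|=\|(w_{x,r}-a_x)P^0\|\leq2\alpha_r\qquad\textrm{for }0\leq r\leq L.
\]
Thus $u_{x,r}=(1-\Pi_{x,r})(w_{x,r}-a_x)(1-\Pi_{x,r})$ is within $5\alpha_r$ of $w_x-a_x$.

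Set $b_{x,0}=u_{x,0}$ and $b_{x,r}=u_{x,r}-u_{x,r-1}$ for $1\leq r\leq L$. These Hermitian operators are supported in $B(x,2r+3)$, annihilate $\Pi_{x,r}$, and have norm at most $\beta_r=10e^{1/\xi}\alpha_r$. The $q_y$ are commuting projectors, so
\[
b_{x,r}\succeq-\beta_r(1-\Pi_{x,r})\succeq-\beta_r\sum_{y\in B(x,2r+2)}q_y.
\]
Define
\[
\tilde p_x=\sum_{r=0}^L\Big(b_{x,r}+\beta_r\sum_{y\in B(x,2r+2)}q_y\Big)+\Big(\frac12-\sum_{r=0}^L\beta_r|B(x,2r+2)|\Big)q_x.
\]
This operator is exponentially localized at $x$ and annihilates $P^0$. For $\varepsilon_0$ small enough, the last coefficient is at least $3/8$, so $\tilde p_x\succeq\frac38q_x$. With $E=\sum_xa_x$, summing over $x$ gives
\begin{align}
U(s_*)^*H(s_*)U(s_*)=E+\sum_x\tilde p_x+\tilde Z,\qquad\|\tilde Z\|\leq5n\alpha_L.
\label{eq:normalform}
\end{align}

Since $L\geq C\log n$, we may assume $\|\tilde Z\|\leq1/64$. The operator $\sum_x\tilde p_x$ vanishes on the range of $P^0$ and is at least $3/8$ on its complement. By Weyl's inequality, every eigenvalue of $H(s_*)$ is either within $1/32$ of the smallest one, or at least $11/32$ above it. Both bounds are strictly better than~\eqref{eq:gap} with $\gamma=1/4$. By continuity, $s_*=1$.

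Finally, $|E-E_0|\leq\|\tilde Z\|$. Conjugating~\eqref{eq:normalform} by $U(1)$ gives the desired decomposition with $p_x=U(1)\tilde p_xU(1)^*$, which is localized by (LR2). Lemma~\ref{lem:sdp} gives the bound on $\val_{2r}$.
\end{proof}

\section{Conclusions}

Once exponential tails are allowed, frustration-freeness places no restriction on gapped, locally indistinguishable ground spaces, in any dimension. It does restrict the Hamiltonian, as Proposition~\ref{prop:toric} shows. In both the general and the perturbative setting, the first-order conditions provide an exponentially localized candidate certificate, and the two settings differ only in how positivity is obtained.

Several questions are left open. We do not know from this argument whether every gapped phase contains a gapped frustration-free Hamiltonian of strictly finite range, necessarily with a different ground space in general. The example of Proposition~\ref{prop:toric} is not translation invariant, and it would be useful to know whether translation invariance and a stable gap suffice for $H$ itself to have a certificate in topologically ordered phases. Lastly, Theorem~\ref{thm:main} bounds the gap of $\hat H$ on the whole system. It makes no claim about restrictions of $\hat H$ to subregions, which enter some applications of frustration-freeness~\cite{mz}.

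\appendix

\section{Gaussian filters are local and almost exact}\label{app:filter}

This appendix proves Lemma~\ref{lem:filter}. We may assume $\|A\|=1$. Recall that $\sigma^2=R/\gamma\geq1$.

\begin{enumerate}
\item \emph{Norm and locality.} For $f=G_R$ and for $f=W_R$, we have $|f(t)|\leq2\sigma e^{-t^2/(2\sigma^2)}$. In particular, $\|f\|_{L^1}\leq6\sigma^2$, which gives the bound on $\|W_R[A]\|$. Use (LR1) for $|t|\leq R/(2v)$ and the trivial bound elsewhere. This yields
\[
\|f[A]-\cE_{x,2R}f[A]\|\leq C\sigma^2\big(R^de^{-R/2}+e^{-\gamma R/(8v^2)}\big)\leq Ce^{-\mu R}.
\]

\item \emph{A bound on frequency multipliers.} If $\phi$ belongs to the Sobolev space $H^1(\RR)$, then $\phi=\hat f$ with $\|f\|_{L^1}\leq\|\phi\|_{H^1}$, by the Cauchy--Schwarz inequality and Plancherel's theorem. Hence multiplying the entries $A_{EE'}$ by $\phi(E-E')$ gives an operator of norm at most $\|\phi\|_{H^1}$.

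By~\eqref{eq:gap}, the entries of $PAP$ have $|E-E'|\leq\gamma/4$, and those of $QAP$ have $E-E'\geq3\gamma/4$. Fix smooth cutoffs depending only on $\gamma$. The first, $\zeta_0$, equals $1$ on $[-\gamma/4,\gamma/4]$ and is supported in $[-3\gamma/8,3\gamma/8]$. The second, $\zeta_1$, equals $1$ on $[3\gamma/4,\infty)$ and is supported in $[5\gamma/8,\infty)$.

\item \emph{The filter $G_R$.} Since $\hat G_R(\omega)=e^{-\sigma^2\omega^2/2}$, we get
\[
\|Q\,G_R[A]\,P\|\leq\|\zeta_1\hat G_R\|_{H^1}\leq Ce^{-\mu R}.
\]

\item \emph{The filter $W_R$.} The function $F(t)=\frac{\sin(\gamma t/2)}{\pi t}e^{-t^2/(2\sigma^2)}$ has Fourier transform
\[
\kappa(\omega)=\frac{\sigma}{\sqrt{2\pi}}\int_{-\gamma/2}^{\gamma/2}e^{-\sigma^2(\omega-u)^2/2}\,du.
\]
In the sense of distributions, $W_R'=F-\kappa(0)\delta_0$. Therefore
\[
\hat W_R(\omega)=\frac{\kappa(0)-\kappa(\omega)}{i\omega}=i\int_0^1\kappa'(s\omega)\,ds.
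\]
The entries of $(W_R[A]-\cI(A))P$ are those of $AP$ multiplied by $\phi(E-E')$, where
\[
\phi(\omega)=\zeta_0(\omega)\hat W_R(\omega)+\zeta_1(\omega)\,\frac{\kappa(0)-1-\kappa(\omega)}{i\omega}.
\]
Both cutoffs are supported at distance at least $\gamma/8$ from $\pm\gamma/2$. On the support of $\zeta_0$, the functions $\kappa'$ and $\kappa''$ are bounded by $C\sigma^3e^{-\sigma^2\gamma^2/128}$, hence so are $\hat W_R$ and its derivative. On the support of $\zeta_1$, the functions $\kappa$ and $\kappa'$ obey the same bound, and $1/\omega$ is in $H^1$ there. Also, $0\leq1-\kappa(0)\leq2e^{-\sigma^2\gamma^2/8}$. Altogether,
\[
\|\phi\|_{H^1}\leq C\sigma^3e^{-\gamma R/128}\leq Ce^{-\mu R},
\]
which is the last estimate of the lemma.
\end{enumerate}

\end{document}
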